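\documentclass{amsart}
\usepackage{amssymb}
\usepackage{cite}

\newtheorem{tw}{Theorem}[section]
\newtheorem{prop}[tw]{Proposition}
\newtheorem{lem}[tw]{Lemma}
\newtheorem{cor}[tw]{Corollary}
\theoremstyle{remark}
\newtheorem{uw}[tw]{Remark}
\newtheorem{ex}[tw]{Example}

\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\ad}{ad}
\numberwithin{equation}{section}

\begin{document}

\title[Subgroups generated by two mapping classes]
{Subgroups generated by two elements of a finite index subgroup of the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
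Leininger and Margalit proved that two pure braids either commute or generate a free group of rank 2. We show that the mapping class group of every compact surface with punctures, orientable or not, has a subgroup of finite index with the same property. In particular, there is an exponent $m$, depending only on the surface, such that the $m$-th powers of any two mapping classes commute or generate a free group. This answers a question of Leininger and Margalit. We also prove their conjecture on the Torelli group for all pairs with one element sufficiently deep in the Johnson filtration, and for all pairs in the Johnson kernel whose commutator avoids finitely many conjugacy classes.
\end{abstract}

\maketitle

\section{Introduction}
Throughout the paper $N$ is a compact connected surface with a finite set of punctures. It may be nonorientable and it may have boundary. Its \emph{mapping class group} $\M(N)$ consists of the isotopy classes of diffeomorphisms which fix $\partial N$ pointwise, permute the punctures, and preserve the orientation if there is one. The letter $S$ is reserved for a closed orientable surface of genus $g\geq 2$. Its \emph{Torelli group} $\I$ is the kernel of the action of $\M(S)$ on $H_1(S;\zz)$. We call a pair $(f,h)$ of elements of a group \emph{free} if $\gen{f,h}$ is a free group of rank 2, or equivalently, if $f$ and $h$ satisfy no nontrivial relation.

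Two Dehn twists about essential two-sided curves with intersection number at least 2 form a free pair. This is due to Ishida \cite{Ishida} for orientable surfaces and to Stukow \cite{StukowTwists} for nonorientable ones. For two arbitrary mapping classes, Ivanov \cite{Ivanov} and McCarthy \cite{McCarthy} showed that some of their powers commute or form a free pair; see \cite{Koberda,OhPark} for generalizations. The exponent in these results depends on the pair. Fujiwara \cite{Fujiwara} made it depend only on the surface when both classes are pseudo-Anosov. In genus zero no powers are needed once we pass to a subgroup of finite index:

\begin{tw}[Leininger--Margalit \cite{LM}]\label{tw:LM}
Any two elements of the pure braid group either commute or form a free pair.
\end{tw}

Right-angled Artin groups have the same property by a theorem of Baudisch \cite{Baudisch}. The proof of Theorem \ref{tw:LM} fills in the punctures one at a time, so it has no counterpart on a closed surface. Leininger and Margalit posed two problems about positive genus. They asked whether the exponent in the theorem of Ivanov and McCarthy can be chosen to depend only on the surface (Question 1 of \cite{LM}). This property is now called the uniform power alternative \cite{HMS}. They also conjectured that any two elements of $\I$ commute or form a free pair (Conjecture 5.1 of \cite{LM}). Stukow \cite{StukowBP} deduced the conjecture for symmetric bounding pair maps from his theorem on nonorientable surfaces.

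Our aim is to carry Theorem \ref{tw:LM} over to all surfaces. We prove the following.
\begin{enumerate}
\item[(A)] \emph{For every $N$, the group $\M(N)$ has a normal subgroup of finite index in which any two elements either commute or form a free pair} (Theorem \ref{tw:main}). In particular, the question of Leininger and Margalit has a positive answer (Corollary \ref{cor:powers}).
\item[(B)] \emph{In each genus, their conjecture holds whenever one of the two elements lies in a sufficiently deep term of the Johnson filtration} (Theorem \ref{tw:deep}).
\item[(C)] \emph{In each genus, it holds for all pairs in the Johnson kernel whose commutator lies outside a fixed finite set of conjugacy classes of $\M(S)$} (Theorem \ref{tw:finite}).
\end{enumerate}
By (A), the conjecture is also true in a finite index subgroup of $\I$. We do not prove it for the whole of $\I$.

All three results come from one principle: in a suitable congruence subgroup, a pair which is not free has a short commutator. The idea of looking at the commutator comes from the last step of the proof in \cite{LM}, which uses a theorem of Kapovich and Weidmann \cite{KWtrees} on two-generator groups acting on trees. We replace the trees by the hyperbolic spaces of Bestvina, Bromberg and Fujiwara \cite{BBF}. The main point is to show that on these spaces the displacement of a point by a mapping class is bounded in terms of its displacement by any nonzero power of that class.

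Section \ref{sec:pre} fixes notation and lists the facts about mapping class groups that we use. In Section \ref{sec:ex} we describe two kinds of relations which have to be excluded. Section \ref{sec:pairs} proves the commutator estimate for isometries of a hyperbolic space, and in Sections \ref{sec:curve}, \ref{sec:quasi} and \ref{sec:overlap} we construct actions to which it applies. Section \ref{sec:comm} transfers the estimate to $\M(S)$, and Section \ref{sec:short} describes the mapping classes which satisfy it. The theorems are stated and proved in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:pre}
We write $[f,h]=fhf^{-1}h^{-1}$, and $t_a$ denotes the Dehn twist about a simple closed curve $a$. For an isometry $u$ of a metric space $X$ put
\[\Delta_X(u)=\inf_{p\in X}d(p,up),\qquad \ell_X(u)=\lim_{n\to\infty}\tfrac1n d(p,u^np).\]
Both numbers are invariant under conjugation and inversion. For all $p$ and $n$ we have $|n|\,\ell_X(u)\leq d(p,u^np)$, so $\ell_X\leq\Delta_X$. We fix a word length $|\cdot|$ on $\M(S)$ and write $\|f\|=\lim |f^n|/n$.

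Let $\Pi=\Pi_1=\pi_1(S)$ and $\Pi_{k+1}=[\Pi,\Pi_k]$. The groups $\Pi/\Pi_{k+1}$ are torsion free \cite{Labute}. The \emph{Johnson filtration} consists of the normal subgroups
\[\J_k=\ker\bigl(\M(S)\to\Out(\Pi/\Pi_{k+1})\bigr),\qquad k\geq1.\]
Thus $\J_1=\I$, and $\K=\J_2$ is the \emph{Johnson kernel}.

\begin{prop}[Bass--Lubotzky \cite{BassLub}, Asada \cite{Asada}]\label{prop:johnson}
We have $\bigcap_k\J_k=1$ and $[\I,\J_k]\subseteq\J_{k+1}$. Each $\J_k/\J_{k+1}$ is a free abelian group of finite rank.\qed
\end{prop}

Let $Q$ be the finite group obtained from $\Pi/\Pi_3$ by killing all cubes. We will work with two normal subgroups of finite index in $\M(S)$:
\[\M[3]=\ker\bigl(\M(S)\to \mathrm{GL}(H_1(S;\zz/3))\bigr),\qquad \K[3]=\ker\bigl(\M(S)\to\Out(Q)\bigr).\]
Clearly $\I\subseteq\M[3]$ and $\K\subseteq\K[3]\subseteq\M[3]$.

A \emph{domain} is the isotopy class of a compact connected subsurface of $S$ with essential boundary which is not a pair of pants. Annuli and $S$ itself are domains. Two domains \emph{overlap} if they are neither disjoint nor nested. There are finitely many $\M(S)$-orbits of domains, and two distinct domains in one orbit are never nested.

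\begin{prop}[Ivanov, Chapters 1 and 3 of \cite{Ivanov}]\label{prop:ivanov}
The group $\M[3]$ is torsion free, and every $f\in\M[3]$ has the following properties.
\begin{enumerate}
\item If a nonzero power of $f$ preserves a domain $Y$, then $f$ preserves $Y$ and each component of $\partial Y$. In particular, $f$ does not exchange the two sides of an annulus.
\item Every $f$-invariant multicurve is contained in an $f$-invariant multicurve $\sigma$ such that $f$ preserves each component of $S\setminus\sigma$ and induces on it either the identity or a pseudo-Anosov class.\qed
\end{enumerate}
\end{prop}

Each domain $Y$ has a \emph{curve graph} $\C(Y)$, defined as in \cite{MM2}. It is the Farey graph for a one-holed torus or a four-holed sphere, and a graph of arcs for an annulus. If $\mu$ and $\mu'$ are markings, or curves which cut $Y$, then $D_Y(\mu,\mu')$ is the diameter of the union of their subsurface projections to $\C(Y)$. For fixed $\mu$ and $\mu'$ this number is bounded independently of $Y$. The pants graph of $S$ is denoted by $\PP$. Finally, $\{x\}_T$ equals $x$ if $x>T$, and $0$ otherwise.

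\begin{prop}[Masur--Minsky \cite{MM1,MM2}; see also \cite{Brock,Mangahas}]\label{prop:MM}
There are constants $\lambda\in(0,1]$ and $M$, depending only on $S$, such that the following hold.
\begin{enumerate}
\item The graphs $\C(Y)$ are uniformly hyperbolic.
\item If $f$ preserves $Y$ and induces a pseudo-Anosov class on it, then $\ell_{\C(Y)}(f)\geq\lambda$.
\item If $Z$ is a proper subdomain of $Y$, and every vertex of a geodesic from $p$ to $q$ in $\C(Y)$ cuts $Z$, then $D_Z(p,q)\leq M$.
\item Let $\mu$ be a complete marking with underlying pants decomposition $P$. For every sufficiently large $T$ there is $A$ such that for all $f\in\M(S)$
\[|f|\leq A+A\sum_{Y}\{D_Y(\mu,f\mu)\}_T.\]
The same bound holds for $d_{\PP}(P,fP)$, with the sum taken over nonannular domains only.\qed
\end{enumerate}
\end{prop}

\section{Two sources of relations}\label{sec:ex}
In the full mapping class group, a relation between $f$ and $h$ puts no bound on the size of $[f,h]$. The following examples, in which $g\geq3$, show two reasons for this.

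\begin{ex}[Section 5 of \cite{LM}]\label{ex:disjoint}
Let $f=t_ct_{c'}^{-1}$ be a bounding pair map, and let $a$ be a curve which meets each of $c$ and $c'$ once. Then $f(a)$ is disjoint from $a$ and not isotopic to it. Hence $t_a^n$ commutes with $ft_a^nf^{-1}$, and the pair $(f,t_a^n)$ is not free. Its commutators $t_{f(a)}^nt_a^{-n}$, for $n\geq1$, are nontrivial and pairwise nonconjugate. In particular, the subgroup in statement (A) cannot contain $\I$.
\end{ex}

\begin{ex}\label{ex:root}
Let $c$ bound a subsurface $U$ of genus 2. Let $f$ be the identity outside $U$, and a hyperelliptic involution on $U$ away from a collar of $c$, so that $f^2=t_c$. Choose a curve $a\subset U$ which intersects $f(a)$ essentially. Then $t_a^n$ commutes with $f^2$, so $(f,t_a^n)$ is not free. However, $[f,t_a^n]$ is pseudo-Anosov on the subsurface filled by $a$ and $f(a)$, and its stretch factor tends to infinity with $n$.
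\end{ex}

In the first example a domain is moved off itself. In the second, a power of $f$ fixes much more than $f$ does. We will exclude the first phenomenon in Section \ref{sec:overlap}, and a coarse form of the second in Sections \ref{sec:curve} and \ref{sec:quasi}.

\section{Pairs of isometries of a hyperbolic space}\label{sec:pairs}
We say that an isometric action of a group $G$ on $X$ has \emph{controlled roots} if there is a nondecreasing function $\rho\colon[0,\infty)\to[0,\infty)$ such that
\begin{equation}\label{eq:roots}
d(p,up)\leq\rho\bigl(d(p,u^np)\bigr)\qquad\text{for all $u\in G$, $p\in X$ and $n\neq0$.}
\end{equation}
It is essential that $\rho$ does not depend on $n$. It suffices to check \eqref{eq:roots} for $n\geq1$. If $X$ is a graph with edges of bounded length, then it suffices to check it for vertices, at the cost of enlarging $\rho$.

In this section $X$ is a geodesic space, $\delta\geq1$, and
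\[(q|r)_p=\tfrac12\bigl(d(p,q)+d(p,r)-d(q,r)\bigr).\]
We assume that $X$ is $\delta$-hyperbolic in the following sense: the points at distance $t\leq(q|r)_p$ from $p$ on any geodesics $[p,q]$ and $[p,r]$ are at most $\delta$ apart. Then each side of a geodesic triangle lies within $\delta$ of the other two, each side of a geodesic quadrilateral lies within $2\delta$ of the other three, and
\begin{equation}\label{eq:four}
(q|r)_p\geq\min\{(q|z)_p,(z|r)_p\}-\delta.
\end{equation}
We write $\Delta$ for $\Delta_X$. This section is devoted to the following estimate.

\begin{prop}\label{prop:pairs}
Suppose that $G$ acts on $X$ by isometries and satisfies \eqref{eq:roots}. If $f,h\in G$ and the pair $(f,h)$ is not free, then
\[\Delta([f,h])\leq 12\rho(100\delta)+420\delta.\]
\end{prop}

Two pairs are \emph{Nielsen equivalent} if they are related by a sequence of moves which exchange the entries, invert an entry, or multiply one entry by the other. These moves preserve the subgroup generated by the pair. They also preserve its commutator, up to conjugation and inversion. So in the proof we may replace $(f,h)$ by any equivalent pair.

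The first lemma is the two-generator case of a theorem of Kapovich--Weidmann \cite{KWhyp} and Arzhantseva \cite{Arzh}. We include a direct proof.

\begin{lem}\label{lem:short}
If $(f,h)$ is not free, then it is Nielsen equivalent to a pair $(a,b)$ with $\Delta(a)<100\delta$.
\end{lem}
\begin{proof}
Suppose that $\Delta\geq100\delta$ on both entries of every equivalent pair. Choose an equivalent pair $(a,b)$ and a point $p$ so that $d(p,ap)+d(p,bp)$ is within $\delta$ of its infimum over all such choices. In this proof we write $|u|=d(p,up)$ and $(u|v)=(up|vp)_p$. A \emph{letter} is one of the four symbols $a^{\pm1},b^{\pm1}$. For each letter $s$ choose a geodesic $\gamma_s$ from $p$ to $sp$, in such a way that $\gamma_{s^{-1}}(t)=s^{-1}\gamma_s(|s|-t)$.

Fix a letter $s$ and let $m$ be the midpoint of $\gamma_s$. Then $s^{-1}m$ is the midpoint of $\gamma_{s^{-1}}$. We have
\begin{equation}\label{eq:self}
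(s|s^{-1})\leq\tfrac12|s|-40\delta,
\end{equation}
since otherwise $d(m,s^{-1}m)\leq81\delta$. If $u\neq s^{\pm1}$ is a letter, then $(u^{-1}s,s)$ and $(u,u^{-1}s)$ are equivalent to $(a,b)$. Hence $|u^{-1}s|\geq\max\{|u|,|s|\}-\delta$, that is
\begin{equation}\label{eq:other}
(u|s)\leq\tfrac12\bigl(\min\{|u|,|s|\}+\delta\bigr).
\end{equation}

We claim that for all letters $u\neq s$ and $v\neq s^{-1}$
\begin{equation}\label{eq:gap}
(u|s)+(v|s^{-1})\leq|s|-3\delta.
\end{equation}
Each summand is at most $\frac12(|s|+\delta)$. So if \eqref{eq:gap} fails, then each exceeds $\frac12(|s|-7\delta)$. By \eqref{eq:self}, neither $u$ nor $v$ equals $s^{\pm1}$. By \eqref{eq:self} and \eqref{eq:four}, $u\neq v$. Thus $v=u^{-1}$. Put $t=\frac12|s|-4\delta$, and note that $|u|>2t$ by \eqref{eq:other}. The point $m$ is within $5\delta$ of $\gamma_u(t)$, and $s^{-1}m$ is within $5\delta$ of $\gamma_{u^{-1}}(t)=u^{-1}\gamma_u(|u|-t)$. Therefore
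\[d(m,us^{-1}m)\leq|u|-2t+10\delta=|u|-|s|+18\delta.\]
Also $d(m,sm)\leq|s|$. So the two displacements of $m$ under the pair $(s,us^{-1})$ add up to at most $|u|+18\delta<|u|+|s|-\delta$. This contradicts the choice of $(a,b)$ and $p$, and proves \eqref{eq:gap}.

Now let $s_1\cdots s_n$ be a reduced word with $n\geq2$. Put $z_i=s_1\cdots s_ip$ and
\[c_i=(z_{i-1}|z_{i+1})_{z_i}=(s_i^{-1}|s_{i+1}).\]
We show by induction that $(z_0|z_{i+1})_{z_i}\leq c_i+\delta$ for $1\leq i<n$. This is clear for $i=1$. For $i>1$ the inductive hypothesis and \eqref{eq:gap} give
\[(z_0|z_{i-1})_{z_i}=|s_i|-(z_0|z_i)_{z_{i-1}}\geq|s_i|-c_{i-1}-\delta\geq c_i+2\delta,\]
and the assertion follows from \eqref{eq:four}. In particular $(z_0|z_n)_{z_{n-1}}\leq c_{n-1}+\delta<|s_n|$, so $z_n\neq z_0$. Hence $(a,b)$ is free, a contradiction.
\end{proof}

Let $a\in G$ satisfy $\Delta(a)<100\delta$. Define the \emph{core} $A$ of $a$ to be the union of all geodesic segments with both endpoints in the set
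\[A_0=\{z\in X: d(z,a^kz)\leq100\delta\text{ for some }k\neq0\}.\]
The core is nonempty and $a$-invariant. Any two of its points are joined inside $A$ by a path made of three geodesics. Hence every geodesic with endpoints in $A$ stays within $2\delta$ of $A$.

Put $r=\rho(100\delta)$ and $\kappa=3r+4\delta$. Then
\begin{equation}\label{eq:core}
d(z,az)\leq\kappa\qquad\text{for all $z\in A$.}
\end{equation}
Indeed, let $z\in[z_1,z_2]$ with $z_1,z_2\in A_0$. By \eqref{eq:roots} we have $d(z_i,az_i)\leq r$, so $z$ is within $r+2\delta$ of a point $z'\in a[z_1,z_2]$. Comparing the distances of $z'$ and $az$ from $az_1$ gives $d(z',az)\leq2r+2\delta$.

An \emph{exit} from $A$ is a geodesic $\gamma\colon[0,D]\to X$ such that $D\geq100\delta$, $\gamma(0)\in A$, and $d(\gamma(t),A)\geq t-\delta$ for all $t$. It determines the set
\[H(\gamma)=\{z: d(z,\gamma(D))\leq d(z,\gamma(0))\}=\{z:(z|\gamma(D))_{\gamma(0)}\geq D/2\}.\]

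\begin{lem}\label{lem:exits}
Let $\gamma$ and $\gamma'$ be exits from $A$ of the same length $D$.
\begin{enumerate}
\item $H(\gamma)$ is disjoint from $A$.
\item If $H(\gamma)$ meets $H(\gamma')$, then the midpoints of $\gamma$ and $\gamma'$ are at most $6\delta$ apart.
\item The sets $a^kH(\gamma)$, for $k\in\zz$, are pairwise disjoint.
\end{enumerate}
\end{lem}
\begin{proof}
Let $p,p'$ be the initial points and $m,m'$ the midpoints of $\gamma,\gamma'$. Take $z\in H(\gamma)$, and let $x\in[p,z]$ be at distance $D/2$ from $p$. Then $d(x,m)\leq\delta$, so $d(x,A)\geq D/2-2\delta>3\delta$. In particular $z\notin A$, which is (1).

Suppose also that $z\in H(\gamma')$, and define $x'\in[p',z]$ in the same way. The point $x$ is more than $\delta$ away from $[p,p']$. Hence it is within $\delta$ of the point $x''\in[p',z]$ with $d(z,x'')=d(z,x)$. Since $d(x'',p')\geq D/2-3\delta$, we get $d(z,p')\geq d(z,p)-3\delta$. By symmetry $|d(z,p)-d(z,p')|\leq3\delta$, which means that $d(x',x'')\leq3\delta$. This gives (2).

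For (3), apply (2) to $\gamma'=a^k\gamma$, and note that $m\notin A_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pairs}]
Let $(a,b)$ be given by Lemma \ref{lem:short}, and let $A$ be the core of $a$. The element $bab^{-1}$ moves the points of $bA$ by at most $\kappa$. So if $d(A,bA)\leq100\delta$, then $\Delta([a,b])\leq2\kappa+202\delta$, and we are done.

Otherwise choose a geodesic $\gamma$ from $A$ to $bA$ of length $D\leq d(A,bA)+\delta$, and let $m$ be its midpoint. Both $\gamma$ and $\gamma'(t)=b^{-1}\gamma(D-t)$ are exits from $A$. The sets $H_1=H(\gamma)$ and $H_{-1}=H(\gamma')$ satisfy
\[b^{\varepsilon}(X\setminus H_{-\varepsilon})\subseteq H_{\varepsilon}\qquad\text{for }\varepsilon=\pm1.\]
Suppose that all the sets $a^kH_\varepsilon$ are pairwise disjoint. Then $a$ has infinite order. Moreover, by induction on $n\geq1$, a reduced word $a^{k_n}b^{\varepsilon_n}\cdots a^{k_1}b^{\varepsilon_1}a^{k_0}$ with $\varepsilon_i=\pm1$ maps $A$ into $a^{k_n}H_{\varepsilon_n}$, which is disjoint from $A$. Thus $(a,b)$ is free, contrary to our assumption. By Lemma \ref{lem:exits}(3), it follows that $H_1$ meets $a^kH_{-1}$ for some $k$. By Lemma \ref{lem:exits}(2), the element $c=a^kb^{-1}$ then moves $m$ by at most $6\delta$.

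The pair $(a,c)$ is equivalent to $(f,h)$, and $c$ has a core $C$. If $d(A,C)\leq100\delta$, then \eqref{eq:core} gives $\Delta([a,c])\leq4\kappa+404\delta$, which is the required bound. Otherwise choose a geodesic $\eta$ from $A$ to $C$ of length at most $d(A,C)+\delta$. It is an exit from $A$, and its reverse $\bar\eta$ is an exit from $C$. The sets $U=X\setminus H(\eta)$ and $V=X\setminus H(\bar\eta)$ are nonempty and disjoint. By Lemma \ref{lem:exits}(3), $a^jV\subseteq U$ and $c^jU\subseteq V$ for all $j\neq0$. So $(a,c)$ is free by the ping-pong lemma (Lemma 3.15 of \cite{FM}), a contradiction.
\end{proof}

\section{Roots in curve graphs}\label{sec:curve}
We begin the verification of \eqref{eq:roots} with a single curve graph.

\begin{prop}\label{prop:curve}
There is a nondecreasing function $\rho_0$, depending only on $S$, with the following property. If $f\in\M[3]$ preserves a domain $Y$, $p$ is a vertex of $\C(Y)$, $n\geq1$ and $d(p,f^np)\leq R$, then $d(p,fp)\leq\rho_0(R)$.
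\end{prop}
\begin{proof}
\emph{The case of an annulus.} A vertex $p$ of $\C(Y)$ is an arc which crosses the compactified annular cover, taken up to homotopy fixing its endpoints. Identify this cover with $(\mathbb{R}/\zz)\times[0,1]$. Lift $p$ to an arc from $(x_0,0)$ to $(x_1,1)$ in $\mathbb{R}\times[0,1]$, and put $w(p)=x_1-x_0$. The distance between two distinct vertices is one more than their minimal number of interior intersections. Hence $d(p,q)$ differs from $|w(p)-w(q)|$ by at most 2.

By Proposition \ref{prop:ivanov}(1), $f$ preserves each boundary circle of the cover. So a lift of $f$ acts on the two boundary lines by increasing homeomorphisms $F_0,F_1$ which commute with the unit translation. Their translation numbers $\tau_0,\tau_1$ satisfy $|F_i^n(x)-x-n\tau_i|\leq1$ for all $x$. Thus $d(p,f^np)$ differs from $n|\tau_1-\tau_0|$ by at most 4 for every $n\geq1$. It follows that $d(p,fp)\leq R+8$.

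\emph{The pseudo-Anosov case.} Suppose that $f$ induces a pseudo-Anosov class on $Y$. The points $p_j=f^{nj}p$, for $j\in\zz$, satisfy
\[\lambda|i-j|\leq d(p_i,p_j)\leq R|i-j|.\]
So $(p_j)$ and $(fp_j)$ are bi-infinite quasi-geodesics at finite Hausdorff distance, with constants depending only on $R$ and $S$. By the stability of quasi-geodesics there is $D=D(R,S)$ such that $d(fp,p_j)\leq D$ for some $j$. Then $\lambda|nj-1|\leq D$, so $|j|\leq D/\lambda+1$. Therefore $d(p,fp)\leq D+R(D/\lambda+1)$.

\emph{The remaining case.} We may assume that $Y$ is not an annulus, that $f$ acts nontrivially on $\C(Y)$, and that it is not pseudo-Anosov on $Y$. Extend $\partial Y$ to a multicurve $\sigma$ as in Proposition \ref{prop:ivanov}(2). Either $f$ is pseudo-Anosov on a component of $Y\setminus\sigma$, or it induces a nontrivial multitwist on $Y$. In both situations there is a proper $f$-invariant subdomain $Z$ of $Y$ with $\ell_{\C(Z)}(f)\geq\lambda$, such that some component $q$ of $\partial Z$ is a vertex of $\C(Y)$. This vertex is fixed by $f$, and every vertex which does not cut $Z$ is within distance 1 of it.

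Fix an integer $j>M/\lambda$. If $p$ cuts $Z$, then $D_Z(p,f^{nj}p)\geq j\lambda>M$. Hence, by Proposition \ref{prop:MM}(3), a geodesic from $p$ to $f^{nj}p$ always contains a vertex which does not cut $Z$. Its length is at most $jR$. Thus $d(p,q)\leq jR+1$, and $d(p,fp)\leq2jR+2$.
\end{proof}

\section{Roots in quasi-trees of curve graphs}\label{sec:quasi}
In this section $\Gamma$ is a subgroup of $\M[3]$, and $\Y$ is a nonempty $\Gamma$-invariant family of pairwise overlapping domains. The subsurface projections between the members of $\Y$ satisfy the projection axioms (Section 5 of \cite{BBF}). We need the sharpened form of these axioms due to Bestvina, Bromberg, Fujiwara and Sisto (Theorem 4.1 and Lemma 4.13 of \cite{BBFS}). It provides a constant $\theta>0$ and a $\Gamma$-equivariant system of nonempty sets of vertices $\pi_Y(Z)\subseteq\C(Y)$, for distinct $Y,Z\in\Y$. Each $\pi_Y(Z)$ lies within a uniformly bounded distance of the subsurface projection of $\partial Z$. With the notation $d_Y(Z,W)=\diam(\pi_Y(Z)\cup\pi_Y(W))$, these sets satisfy:
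\begin{itemize}
\item $\diam\pi_Y(Z)\leq\theta$;
\item if $Y,Z,W$ are distinct and $d_Y(Z,W)>\theta$, then $\pi_W(Z)=\pi_W(Y)$;
\item for given $Z$ and $W$, only finitely many $Y$ satisfy $d_Y(Z,W)>\theta$.
\end{itemize}
From now on a \emph{vertex} means a vertex of one of the graphs $\C(Z)$ with $Z\in\Y$, and we regard these graphs as disjoint. For a vertex $p\in\C(Z)$ put $\pi_Z(p)=\{p\}$, and $\pi_Y(p)=\pi_Y(Z)$ for $Y\neq Z$. We extend the notation $d_Y$ accordingly. Each $d_Y$ satisfies the triangle inequality. For two given vertices $p$ and $q$, only finitely many $Y$ satisfy $d_Y(p,q)>\theta$. For every vertex $p$ and all $Y\neq W$ in $\Y$ we have
\begin{equation}\label{eq:behr}
d_Y(p,W)>\theta\quad\Longrightarrow\quad\pi_W(p)=\pi_W(Y).
\end{equation}
(This is vacuous if $p\in\C(W)$, and true by definition if $p\in\C(Y)$.) In particular,
\begin{equation}\label{eq:min}
\min\{d_Y(p,W),d_W(p,Y)\}\leq\theta.
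\end{equation}

\begin{prop}[Section 6 of \cite{BBFS}; see also Section 2.3 of \cite{BBFqt}]\label{prop:BBFS}
For every sufficiently large $K$, one can add edges of length $K$ to $\bigsqcup_{Y\in\Y}\C(Y)$, in a $\Gamma$-equivariant way, to obtain a hyperbolic geodesic space $\C(\Y)$ such that for all vertices $p,q$
\[\frac14\sum_{Y\in\Y}\{d_Y(p,q)\}_K\leq d(p,q)\leq2\sum_{Y\in\Y}\{d_Y(p,q)\}_K+3K.\qed\]
\end{prop}

We fix such a constant $K>10\theta$. Our goal is the following:

\begin{prop}\label{prop:quasi}
The action of $\Gamma$ on $\C(\Y)$ has controlled roots.
\end{prop}

We will compare the above sums for the pairs $(p,fp)$ and $(p,f^np)$ term by term. An additive error in each term would not be good enough, because many terms may be close to the threshold $K$. The first lemma removes this error. It is a variant of the description of triangles in Section 3 of \cite{BBFS}.

\begin{lem}\label{lem:exact}
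Let $p,q,r$ be vertices. Among the domains $Y\in\Y$ with $d_Y(p,q)>2\theta$ and $d_Y(p,r)>2\theta$, at most one has $\pi_Y(q)\neq\pi_Y(r)$.
\end{lem}
\begin{proof}
Let $Y\neq W$ be two of these domains. By \eqref{eq:min} we may assume that $d_W(p,Y)\leq\theta$. Then $d_W(q,Y)>\theta$ and $d_W(r,Y)>\theta$. So \eqref{eq:behr} gives $\pi_Y(q)=\pi_Y(W)=\pi_Y(r)$.
\end{proof}

\begin{lem}\label{lem:fixed}
Let $p$ be a vertex and $f\in\Gamma$. At most one $f$-invariant domain $Y\in\Y$ has $d_Y(p,fp)>2\theta$.
\end{lem}
\begin{proof}
Let $Y\neq W$ be $f$-invariant. By \eqref{eq:min} we may assume that $d_Y(p,W)\leq\theta$. Applying $f$ we get $d_Y(fp,W)\leq\theta$, so $d_Y(p,fp)\leq2\theta$.
\end{proof}

\begin{lem}\label{lem:moving}
Let $p$ be a vertex, $f\in\Gamma$ and $n\geq1$. If $Y\in\Y$ is not $f$-invariant, then
\[d_Y(fp,f^np)\leq8\theta\quad\text{or}\quad d_Y(p,f^{1-n}p)\leq8\theta.\]
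\end{lem}
\begin{proof}
By Proposition \ref{prop:ivanov}(1), the domains $f^kY$ are pairwise distinct. Put
\[s_i=\pi_Y(f^ip)\quad(i\in\zz),\qquad r_k=\pi_Y(f^kY)\quad(k\neq0).\]
In this proof $d$ denotes the diameter of the union of two subsets of $\C(Y)$. Apply \eqref{eq:behr} to the vertex $f^ip$ and the domain $W=f^{-k}Y$, and translate the conclusion by $f^k$. This gives
\begin{equation}\label{eq:step}
d(s_i,r_{-k})>\theta\quad\Longrightarrow\quad s_{i+k}=r_k.
\end{equation}
By induction we obtain
\begin{equation}\label{eq:ray}
d(s_i,r_{-k})>\theta\ \text{ and }\ d(r_k,r_{-k})>\theta\quad\Longrightarrow\quad s_{i+jk}=r_k\text{ for all }j\geq1.
\end{equation}

Suppose first that $d(r_1,r_{-1})>\theta$. If $d(s_0,s_{1-n})>2\theta$, then $d(s_i,r_{-1})>\theta$ for some $i\leq0$. By \eqref{eq:ray} we then have $s_1=s_n=r_1$, and the lemma follows.

Now suppose that $d(r_1,r_{-1})\leq\theta$, and put $e_i=d(s_i,r_1)$. By \eqref{eq:step} with $k=-1$, the inequality $e_i>\theta$ implies $e_{i-1}\leq\theta$. Moreover, $d(s_{i-1},s_i)=d_{f^{1-i}Y}(p,fp)$ exceeds $\theta$ for only finitely many $i$. Hence
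\begin{equation}\label{eq:almost}
e_i\leq2\theta\qquad\text{for all but finitely many $i$.}
\end{equation}
We claim that $e_i>4\theta$ for at most one index $i$. This will finish the proof, because the sets $\{1,n\}$ and $\{0,1-n\}$ are disjoint.

Assume that $e_i,e_{i'}>4\theta$ with $k=i-i'\neq0$. By \eqref{eq:step}, either $d(s_{i'},r_{-k})\leq\theta$ or $s_i=r_k$. After exchanging $i$ and $i'$ if necessary, we have $d(s_i,r_k)\leq\theta$, and so $d(r_k,r_1)>3\theta$. For large $l$ it follows from \eqref{eq:almost} that $d(s_l,r_k)>\theta$. Then $s_{l-k}=r_{-k}$ by \eqref{eq:step}, and using \eqref{eq:almost} once more we get $d(r_{-k},r_1)\leq2\theta$. Both hypotheses of \eqref{eq:ray} are now satisfied. Therefore $e_{i+jk}=d(r_k,r_1)>3\theta$ for all $j\geq1$, which contradicts \eqref{eq:almost}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:quasi}]
Let $p$ be a vertex, $f\in\Gamma$, $n\geq1$ and $d(p,f^np)\leq R$. Put $R'=4R+K$. By Proposition \ref{prop:BBFS},
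\[\sum_Y\{d_Y(p,f^np)\}_K\leq4R,\qquad\text{so}\qquad d_Y(p,f^np)\leq R'\text{ for all }Y.\]
The same holds for the vertices $fp$ and $f^{1-n}p$, which are also at distance at most $R$. By Lemma \ref{lem:moving}, each domain $Y$ with $d_Y(p,fp)>K$ is of one of the three kinds below. We bound the contribution of each kind to $\sum_Y\{d_Y(p,fp)\}_K$.

\emph{Invariant domains.} By Lemma \ref{lem:fixed} there is at most one such $Y$. Proposition \ref{prop:curve}, applied to a vertex of $\pi_Y(p)$, gives $d_Y(p,fp)\leq\rho_0(R')+2\theta$.

\emph{Domains with $d_Y(fp,f^np)\leq8\theta$.} Each of them satisfies $d_Y(p,f^np)>K-8\theta>2\theta$. By Lemma \ref{lem:exact}, with at most one exception they have $\pi_Y(fp)=\pi_Y(f^np)$, and so $d_Y(p,fp)=d_Y(p,f^np)$. These contribute at most $4R$ in total. The exceptional domain contributes at most $R'+8\theta$.

\emph{Domains with $d_Y(p,f^{1-n}p)\leq8\theta$.} We argue in the same way, applying Lemma \ref{lem:exact} to the vertices $fp,p,f^{1-n}p$. The contribution is again at most $4R+R'+8\theta$.

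By Proposition \ref{prop:BBFS} we conclude that
\[d(p,fp)\leq2\bigl(\rho_0(R')+8R+2R'+18\theta\bigr)+3K.\qedhere\]
\end{proof}

\section{Orbits of domains}\label{sec:overlap}
Section 5 of \cite{BBF} constructs a finite index subgroup of $\M(S)$ whose orbits consist of pairwise overlapping domains. To reach the Torelli group we need a more precise statement.

\begin{prop}\label{prop:overlap}
Let $Y$ be a domain and let $f\in\M(S)$ satisfy $fY\neq Y$. Assume that either $f\in\M[3]$ and $Y$ is not an annulus, or $f\in\K[3]$. Then $Y$ and $fY$ overlap.
\end{prop}
\begin{proof}
Suppose not. Then we can choose representatives so that $Y\cap f(Y)=\emptyset$. All homology in this proof has coefficients in $\zz/3$, and $H=H_1(S)$. Since $f$ acts trivially on $H$, it cannot move a subsurface of positive genus off itself. Indeed, such a subsurface contains two curves with algebraic intersection number 1. In particular $Y$ is planar.

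\emph{Some component $c$ of $\partial Y$ is separating.} Let $U$ and $U'$ be the sides of $c$, with $Y\subseteq U$. One side of $f(c)$ is contained in a side of $c$. Both $U$ and $U'$ have positive genus, so neither $f(U)\subseteq U'$ nor $f(U')\subseteq U$ is possible. Hence one of $U$ and $f(U)$ contains the other. They are homeomorphic, so their difference is an annulus. If $f(U)\subseteq U$, this annulus contains $Y$, and if $U\subseteq f(U)$, it contains $f(Y)$. Thus $Y$ is an annulus isotopic to $f(Y)$, a contradiction.

From now on all components of $\partial Y$ are nonseparating. Let $c$ be one of them, oriented so that $Y$ is on its left. We have $[f(c)]=[c]\neq0$. Therefore $c\cup f(c)$ cuts $S$ into two subsurfaces $U\supseteq Y$ and $U'$, each bounded by both curves.

\emph{$Y$ is not an annulus.} Since $2[c]\neq0$, the oriented boundary of $U$ is $c-f(c)$. So $U$ is on the right of $f(c)$, and $f(Y)\subseteq U'$. The groups $H_1(Y)$ and $H_1(f(Y))$ have the same image in $H$. It lies in the images of both $H_1(U)$ and $H_1(U')$, so by the Mayer--Vietoris sequence it is spanned by $[c]$. On the other hand, its dimension is $b-r$, where $b\geq4$ is the number of components of $\partial Y$ and $r$ is the number of components of $S\setminus Y$. No component of $\partial Y$ separates $S$, so $r\leq b/2$ and $b-r\geq2$. This is a contradiction.

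\emph{$Y$ is an annulus.} In this case $f\in\K[3]$, and so
\[\psi=[f,t_c]=t_{f(c)}t_c^{-1}\in\K[3].\]
Since $fY\neq Y$, both $U$ and $U'$ have positive genus. The group $Q$ is the quotient of the free group of class 2 and exponent 3 on $2g$ generators by the surface relator. Hence its abelianization is $H$, and its commutator subgroup is $\bigwedge^2H/\gen{\omega}$, where $\omega=\sum a_i\wedge b_i$ for a symplectic basis. As $\omega$ is not decomposable, two elements of $Q$ commute if and only if their classes in $H$ are linearly dependent.

Take the base point in $U$, away from the supports of the two twists. Then $\psi$ acts on $Q$ as conjugation by some element $z$. It fixes two loops in $U$ with independent homology classes. So the class of $z$ is zero, and $\psi$ acts trivially on $Q$. Now let $\alpha$ be a loop which follows an arc crossing $c$ once and missing $f(c)$, goes around a nonseparating curve of $U'$, and returns along the same arc. Then $\psi(\alpha)=\beta\alpha\beta^{-1}$, where $[\beta]=\pm[c]$. The classes $[\alpha]$ and $[c]$ are independent, so $\psi(\alpha)\neq\alpha$ in $Q$. This is again a contradiction.
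\end{proof}

\section{The commutator of a pair which is not free}\label{sec:comm}
\begin{prop}\label{prop:comm}
There is a constant $L$, depending only on $S$, such that the following hold for every pair $(f,h)$ which is not free.
\begin{enumerate}
\item If $f,h\in\K[3]$, then $\|[f,h]\|\leq L$.
\item If $f,h\in\M[3]$, then $\ell_{\PP}([f,h])\leq L$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Gamma=\K[3]$, and let $\Y_1,\ldots,\Y_r$ be the $\Gamma$-orbits of domains. There are finitely many of them because $\Gamma$ has finite index. By Proposition \ref{prop:overlap}, Section \ref{sec:quasi} applies to each orbit. So $\Gamma$ acts with controlled roots on the hyperbolic spaces $X_i=\C(\Y_i)$, which we construct with a common constant $K$. By Proposition \ref{prop:pairs} there is $L_0$ such that
\begin{equation}\label{eq:each}
\ell_{X_i}([f,h])\leq L_0\qquad(i=1,\ldots,r)
\end{equation}
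for every pair $(f,h)$ in $\Gamma$ which is not free.

Fix a complete marking $\mu$ and vertices $p_i\in X_i$. There is $B$ such that for all $i$ and all $Y\in\Y_i$, the union of $\pi_Y(p_i)$ with the subsurface projection of $\mu$ has diameter at most $B$. By equivariance,
\[D_Y(\mu,u\mu)\leq d_Y(p_i,up_i)+2B\qquad\text{for $u\in\Gamma$ and $Y\in\Y_i$.}\]
Hence $\{D_Y(\mu,u\mu)\}_T\leq2\{d_Y(p_i,up_i)\}_K$ whenever $T\geq K+4B$. Propositions \ref{prop:MM}(4) and \ref{prop:BBFS} now give a constant $A$ such that
\[|u|\leq A+8A\sum_{i=1}^rd(p_i,up_i)\qquad\text{for all $u\in\Gamma$.}\]
Apply this to $u=[f,h]^n$, divide by $n$, and let $n\to\infty$. By \eqref{eq:each} we obtain $\|[f,h]\|\leq8ArL_0$, which proves (1).

For (2), repeat the argument with $\Gamma=\M[3]$, with the orbits of nonannular domains, and with $d_{\PP}(P,uP)$ in place of $|u|$.
\end{proof}

\begin{uw}
The pairs $(f,t_a^{3n})$ of Example \ref{ex:disjoint} show that the conclusion of (1) fails in $\M[3]$.
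\end{uw}

\section{Mapping classes of bounded translation length}\label{sec:short}
Let $E$ be a complete CAT(0) space or an injective metric space. Then for each $n$ there is a barycenter map $E^n\to E$ which is symmetric, equivariant under isometries, and $\frac1n$-Lipschitz in each variable (see Section 2 of \cite{AHPZ}). An isometry $u$ therefore moves the barycenter of $p,up,\ldots,u^{n-1}p$ by at most $\frac1nd(p,u^np)$. As observed in \cite{AHPZ}, it follows that
\begin{equation}\label{eq:bary}
\Delta_E(u)=\ell_E(u).
\end{equation}

\begin{lem}\label{lem:finite}
For every $L$, the elements $w\in\M(S)$ with $\|w\|\leq L$ form finitely many conjugacy classes.
\end{lem}
\begin{proof}
By a theorem of Haettel, Hoda and Petyt \cite{HHP}, the group $\M(S)$ has a metrically proper and cobounded isometric action on an injective space $E$. Orbit maps are Lipschitz, so $\ell_E(w)$ is bounded in terms of $L$. By \eqref{eq:bary} and coboundedness, a conjugate of $w$ moves a fixed base point by a distance bounded in terms of $L$. Only finitely many elements do this.
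\end{proof}

There is no such finiteness for the pants graph, on which every multitwist has a fixed point. As a substitute we prove the following:

\begin{prop}\label{prop:pants}
For every $L$ there is $k$ such that each nontrivial $w\in\J_k$ satisfies $\ell_{\PP}(w)>L$.
\end{prop}

Call a subset of $\M(S)$ \emph{narrow} if it is contained in a product $\gen{t_1}\gen{t_2}\cdots\gen{t_r}F$, where $t_1,\ldots,t_r$ are Dehn twists and $F$ is a finite set. A finite union of narrow sets is narrow, since we can concatenate the lists of twists. A conjugate of a Dehn twist is a Dehn twist, so a product of two narrow sets is narrow as well.

\begin{lem}\label{lem:narrow}
For every $L$ there is a narrow set which contains a conjugate of each $w\in\M(S)$ with $\ell_{\PP}(w)\leq L$.
\end{lem}
\begin{proof}
By Brock's theorem \cite{Brock}, there is a coarsely equivariant quasi-isometry from $\PP$ to Teichm\"uller space with the Weil--Petersson metric. The completion of this space is CAT(0) \cite{Wolpert}. So by \eqref{eq:bary} there is an integer $D\geq1$, depending only on $L$ and $S$, such that $w$ moves some vertex of $\PP$ by at most $D$.

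For a pants decomposition $P$, let $T(P)$ be the abelian group generated by the twists about its curves. It has finite index in the stabilizer of $P$, so this stabilizer is narrow. The neighbors of $P$ in $\PP$ form finitely many $T(P)$-orbits. Hence, for any two vertices $P$ and $P'$, the set of all $u$ with $d_{\PP}(P,uP')\leq1$ is narrow. Let $\Omega$ be the union of these sets, where $P$ and $P'$ range over a finite set $\mathcal{R}$ of representatives for the $\M(S)$-orbits of vertices.

Join a vertex to its image under $w$ by a sequence $u_0P_0,\ldots,u_DP_D$ in which consecutive terms are equal or adjacent. Here $P_i\in\mathcal{R}$, $P_D=P_0$ and $u_D=wu_0$. Then
\[u_0^{-1}wu_0=(u_0^{-1}u_1)\cdots(u_{D-1}^{-1}u_D)\]
belongs to the narrow set $\Omega^D$.
\end{proof}

\begin{lem}\label{lem:noether}
If $\Omega$ is narrow, then $\Omega\cap\J_k\subseteq\{1\}$ for some $k$.
\end{lem}
\begin{proof}
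We may assume that $\Omega$ is the image of a map
\[\varphi\colon\zz^r\to\M(S),\qquad\varphi(n_1,\ldots,n_r)=t_1^{n_1}\cdots t_r^{n_r}u.\]
Put $Z_k=\varphi^{-1}(\J_k)$. We claim that $Z_k$ is the set of common zeros in $\zz^r$ of a family of rational polynomials.

Let $\mathfrak{n}$ be the Lie algebra of the rational Malcev completion of $\Pi/\Pi_{k+1}$. Let $\alpha$ be an automorphism of $\Pi$ which represents a mapping class $v$, and let $\alpha_*\in\mathrm{GL}(\mathfrak{n})$ be the induced map. If $v\in\J_k$, then $\alpha_*\in\exp(\ad\mathfrak{n})$. Conversely, suppose that $\alpha_*\in\exp(\ad\mathfrak{n})$. Then $v\in\I$, and $\alpha$ acts on $\Pi/\Pi_{k+1}$ as conjugation by an element of the completion. A positive power of this element lies in $\Pi/\Pi_{k+1}$, so a positive power of $v$ lies in $\J_k$. By Proposition \ref{prop:johnson} the group $\I/\J_k$ is torsion free, so $v\in\J_k$. Thus $v\in\J_k$ if and only if
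\[(\alpha_*-1)^k=0\quad\text{and}\quad\sum_{j=1}^{k}\frac{(-1)^{j+1}}{j}(\alpha_*-1)^j\in\ad\mathfrak{n}.\]
These are polynomial conditions on the entries of $\alpha_*$.

Now represent $t_1,\ldots,t_r,u$ by fixed automorphisms of $\Pi$. Each $t_i$ acts unipotently on $H_1(S;\mathbb{Q})=\mathfrak{n}/[\mathfrak{n},\mathfrak{n}]$, and therefore on $\mathfrak{n}$. So the matrix of $t_1^{n_1}\cdots t_r^{n_r}u$ on $\mathfrak{n}$ depends polynomially on $n_1,\ldots,n_r$. This proves the claim.

By Hilbert's basis theorem, the chain $Z_1\supseteq Z_2\supseteq\cdots$ stabilizes. For large $k$ we therefore have $Z_k=\bigcap_jZ_j$, and this set equals $\varphi^{-1}(1)$ by Proposition \ref{prop:johnson}.
\end{proof}

Since the subgroups $\J_k$ are normal, Proposition \ref{prop:pants} follows from Lemmas \ref{lem:narrow} and \ref{lem:noether}.

\section{Pairs generating a free group}\label{sec:main}
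We start with the two results on the conjecture of Leininger and Margalit.

\begin{tw}\label{tw:deep}
For every closed orientable surface $S$ of genus at least 2 there is $k$ with the following property. If $f,h\in\M[3]$ and $[f,h]\in\J_k$, then $f$ and $h$ either commute or generate a free group of rank 2. In particular, this holds for all $f\in\I$ and $h\in\J_k$.
\end{tw}
\begin{proof}
Take $L$ from Proposition \ref{prop:comm}, and then $k$ from Proposition \ref{prop:pants}. If $(f,h)$ is not free, then $\ell_{\PP}([f,h])\leq L$, and so $[f,h]=1$.
\end{proof}

\begin{tw}\label{tw:finite}
For every closed orientable surface $S$ of genus at least 2 there is a finite set $\mathcal{E}\subset\M(S)\setminus\{1\}$ with the following property. If $f,h\in\K[3]$ and $[f,h]$ is not conjugate in $\M(S)$ to an element of $\mathcal{E}$, then $f$ and $h$ either commute or generate a free group of rank 2. In particular, this holds for $f,h$ in the Johnson kernel.
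\end{tw}
\begin{proof}
Combine Proposition \ref{prop:comm}(1) with Lemma \ref{lem:finite}.
\end{proof}

\begin{cor}
There is a constant $m$, depending only on $S$, such that if $f,h\in\K$ do not commute and $|ij|>m$, then $f^i$ and $h^j$ generate a free group of rank 2.
\end{cor}
\begin{proof}
A nontrivial $w\in\I$ lies in $\J_k\setminus\J_{k+1}$ for a unique $k$. Let $\nu(w)$ be the largest integer which divides its image in $\J_k/\J_{k+1}$. This number is invariant under conjugation in $\M(S)$. Let $m\geq0$ bound $\nu$ on $\mathcal{E}\cap\I$.

Suppose that $[f,h]\in\J_k\setminus\J_{k+1}$. By Proposition \ref{prop:johnson} this element is central in $\I/\J_{k+1}$, so $[f^i,h^j]\equiv[f,h]^{ij}$ modulo $\J_{k+1}$. Hence $[f^i,h^j]\neq1$ and $\nu([f^i,h^j])\geq|ij|>m$. Now apply Theorem \ref{tw:finite}.
\end{proof}

We can now prove the main theorem.

\begin{tw}\label{tw:main}
Let $N$ be a compact connected surface with finitely many punctures, orientable or not, and possibly with boundary. Then $\M(N)$ has a normal subgroup of finite index in which any two elements either commute or generate a free group of rank 2.
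\end{tw}
\begin{proof}
Normality can be arranged by passing to the normal core. Note also that if a group has a finite index subgroup of the required kind, then so does each of its subgroups. There is nothing to prove if $\M(N)$ is virtually abelian or virtually free.

\emph{Closed orientable surfaces without punctures.} We may assume that $N=S$ has genus at least 2. The group $\M(S)$ is residually finite \cite{Grossman}. So it has a normal subgroup $\Gamma\subseteq\K[3]$ of finite index which is disjoint from the set $\mathcal{E}$ of Theorem \ref{tw:finite}. No element of $\Gamma$ is conjugate to an element of $\mathcal{E}$, hence $\Gamma$ is as required.

\emph{Closed orientable surfaces with $n\geq1$ punctures.} We may assume that the complement of the punctures has negative Euler characteristic, since otherwise $\M(N)$ is finite. Making each puncture a cone point of order $n+1$ gives a hyperbolic orbifold. A torsion free normal subgroup of finite index in its fundamental group defines a regular covering $S\to N$. It is branched over every puncture, its deck group $G$ is finite, and $S$ has genus at least 2. The liftable classes form a subgroup of finite index in $\M(N)$. By the Birman--Hilden theorem (see \cite{MacHarvey,MargWin}), this subgroup is isomorphic to $\Sigma/G$, where $\Sigma\subseteq\M(S)$ is the group of all lifts. Let $\Gamma\subseteq\M(S)$ be as in the previous case. It is torsion free, so $\Gamma\cap\Sigma$ maps isomorphically onto a subgroup of finite index in $\Sigma/G$.

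\emph{Closed nonorientable surfaces.} Apart from the unpunctured projective plane and Klein bottle, whose mapping class groups are finite, $\M(N)$ embeds in the mapping class group of the orientable double cover, punctured at the preimages of the punctures \cite{BirChil,GGM}. So the previous cases apply.

\emph{Surfaces with boundary.} We may assume that $\M(N)$ is not abelian. Glue a one-holed torus to every component of $\partial N$. This gives a closed surface $N'$, and the induced homomorphism $\M(N)\to\M(N')$ is injective (see \cite{ParisRolfsen} for the orientable case and \cite{StukowGeom} for the nonorientable one). Again the previous cases apply.
\end{proof}

\begin{cor}\label{cor:powers}
For every $N$ as in Theorem \ref{tw:main} there is an integer $m\geq1$ such that for all $f,h\in\M(N)$, the elements $f^m$ and $h^m$ either commute or generate a free group of rank 2.
\end{cor}
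\begin{proof}
Let $m$ be the index of the subgroup in Theorem \ref{tw:main}.
\end{proof}

\end{document}
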